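\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cp}{\mathbb{CP}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}

\begin{document}

\title{Exotic Symplectic Group Actions on 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every nontrivial finite group $G$, we construct a closed simply connected symplectic $4$-manifold with infinitely many symplectic $G$-actions that are conjugate by homeomorphisms but not by diffeomorphisms. When $G$ is cyclic, the manifold can be taken to be a surface in $\cp^3$ with its Fubini--Study form. In particular, every smooth surface of degree at least $6$ has an infinite exotic family of symplectic involutions.
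\end{abstract}

\maketitle

\section{Introduction}

A complex surface of general type has only finitely many automorphisms. Its underlying smooth manifold, on the other hand, can carry an infinite \emph{exotic} family of finite group actions, i.e.\ smooth actions that are all conjugate by homeomorphisms while no two are conjugate by a diffeomorphism. Ue \cite{ue} constructed exotic families for every nontrivial finite group, on $4$-manifolds whose Seiberg--Witten invariants vanish. Fintushel, Stern and Sunukjian \cite{fss} constructed them for cyclic groups on many irreducible $4$-manifolds, including the $K3$ surface and the surfaces of higher degree in $\cp^3$. Chen \cite{chen} later showed that their exotic actions on $K3$ cannot be made symplectic. This leaves the problem of whether there are infinite exotic families of symplectic actions. In this paper we show that there are, for every nontrivial finite group, on a simply connected $4$-manifold, and with a single symplectic form preserved by the whole family. For cyclic groups we obtain the following explicit statement.

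\begin{theorem}\label{theorem:1}
Let $p\geq2$, and let $X\subset\cp^3$ be a smooth surface of degree $d\geq 2p+2$ whose equation is a polynomial in $x,y,z,w^p$. There are infinitely many $\zz_p$-actions on $X$ that preserve the Fubini--Study form and are topologically conjugate to the action generated by
\[ \sigma(x:y:z:w)=(x:y:z:e^{2\pi i/p}w), \]
such that no two of them have conjugate images in $\mathrm{Diff}(X)$.
\end{theorem}

Such surfaces exist exactly when $d\equiv0$ or $1\pmod p$. Since smooth surfaces of a given degree are symplectomorphic, every smooth surface of degree $d\geq6$ has an infinite exotic family of symplectic involutions.

We should mention that more exotic involutions have recently been found by Baraglia \cite{baraglia}, Jo and Tagliente \cite{jt}, and Min \cite{min}. Like those of \cite{fss}, their constructions belong to the smooth category. We know of no earlier infinite exotic family of symplectic actions, even if the invariant form is allowed to vary with the action. As a by-product we also find that the new actions in Theorem~\ref{theorem:1} preserve no complex structure (cf.\ Question~1.4 in \cite{chen}).

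The actions in \cite{fss} are obtained by knotting a branch surface, after which one has to identify the branched cover. We keep the symplectic manifold fixed and conjugate the action on a compact piece of it, by a symplectomorphism that commutes with the action along the boundary of the piece. This symplectomorphism comes from a motion of a braid, through the correspondence between braids and circle-invariant symplectic surfaces used in \cite{fs} and \cite{ep}. Its effect is an equivariant surgery on Lagrangian tori, of the kind that Auroux, Donaldson and Katzarkov \cite{adk} relate to the braiding of branch curves.

In the next section we construct the actions and compute the homology classes of their fixed surfaces. In Section~\ref{section:top} we prove that they are topologically conjugate. In Section~\ref{section:sw} we carry out the construction on surfaces in $\cp^3$ and prove Theorem~\ref{theorem:1} by comparing the fixed surfaces with the Seiberg--Witten basic classes. In Section~\ref{section:generalization} we pass to arbitrary finite groups (see Theorem~\ref{theorem:2}).

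\section{Braid Construction}\label{section:braid}

Fix $p\geq2$ and let $\zeta=e^{2\pi i/p}$. Give $\cc^2\subset\cp^2$ the Fubini--Study form $\omega_0$, and let $\sigma(y,w)=(y,\zeta w)$. The circle action $(y,w)\mapsto(e^{i\theta}y,e^{-i\theta}w)$ commutes with $\sigma$, and its quotient map is
\[
\pi=(h,u):\cc^2\to(-1,1)\times\cc,\qquad
h=\frac{|y|^2-|w|^2}{1+|y|^2+|w|^2},\qquad u=yw .
\]
Away from the origin $\pi$ is a principal circle bundle. Up to a constant factor, $h$ is the moment map. The reduced form on the plane $\{h\}\times\cc$ is $a_h(u)$ times the Euclidean area form, where $a_h(u)$ is a smooth positive function of $(h,u)\neq(0,0)$. If a smooth function $H(h,u)$ has compact support away from $(0,0)$, then the Hamiltonian flow of $H\circ\pi$ preserves $h$ and covers the flow of $H(h,\cdot)$ on each reduced plane.

The $p$ conics $\{u=\zeta^j\}$ are the preimages of the vertical strands of a trivial braid. We move the middle of the strand $u=1$ once around the point $(0,0)$. Choose a smooth function $\chi:\rr\to[0,1]$ with support in $(-\frac14,\frac14)$ and $\chi(0)=1$, and put
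\[ b(h,t)=1+\tfrac34\,\chi(h)\,(e^{2\pi it}-1),\qquad 0\leq t\leq1 . \]
This point stays in the disk $|u-\frac14|\leq\frac34$, which contains no $\zeta^j$ other than $1$. The loop $b(0,\cdot)$ avoids $0$ and winds once around it.

For a small $\delta>0$, let $D_j=\{|u-\zeta^j|\leq\delta\}$ and $N_j=\pi^{-1}((-1,1)\times D_j)$, where $j\in\zz_p$. We assume that the closed disks of radius $2\delta$ about the points $\zeta^j$ are disjoint, miss $0$, and miss the real axis unless their centers are real.

\begin{lemma}\label{lemma:push}
If $\delta$ is small enough, there is a Hamiltonian isotopy of $\cc^2$ that commutes with the circle action, covers maps $(h,u)\mapsto(h,\varphi_{h,t}(u))$, and has the following properties.
\begin{enumerate}
\item Its support is a compact subset of $\{|h|<\frac14,\ |u|<2\}$ that misses the origin and every $N_j$ with $j\neq0$.
\item $\varphi_{h,t}(1)=b(h,t)$.
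\item On $N_0$, the time-one map $\Phi_0$ rotates each orbit through an angle $\vartheta(h)$. Here $\vartheta=0$ for $h\leq-\frac14$ and $\vartheta=2\pi n$ for $h\geq\frac14$, for some integer $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|h|\leq\frac14$ and $|v_1+iv_2|\leq2\delta$, set $\psi_{h,t}(1+v_1+iv_2)=b(h,t)+v_1+iv_2'$, where the real number $v_2'$ is determined by
\[
\int_0^{v_2'}a_h\big(b(h,t)+v_1+is\big)\,ds=\int_0^{v_2}a_h(1+v_1+is)\,ds .
\]
The points $(h,b(h,t))$ form a compact set that misses $(0,0)$ and the other strands. So for small $\delta$ this defines a smooth family of embeddings of a disk, whose images lie in $\{|u|<2\}$ and miss $(0,0)$ and the disks $D_j$, $j\neq0$. These embeddings preserve the reduced area forms, and $\psi_{h,t}$ is the inclusion whenever $b(h,t)=1$.

The velocity field of $t\mapsto\psi_{h,t}$ is Hamiltonian on the image disk. Normalize its Hamiltonian to vanish at $b(h,t)$, so that it is identically zero when $\chi(h)=0$. Cut it off outside a neighborhood of $\psi_{h,t}(D_0)$, extend it by zero, and pull it back by $\pi$. The resulting flow satisfies (1), and $\varphi_{h,t}=\psi_{h,t}$ on $D_0$, which gives (2).

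Since $\psi_{h,1}$ is the inclusion, $\Phi_0$ rotates the orbits in $N_0$ through a smooth angle $\vartheta(h,u)$. Such a map changes $\omega_0$ by a nonzero constant multiple of $d\vartheta\wedge dh$. As $\Phi_0$ is symplectic, $\vartheta$ depends only on $h$. The rest of (3) follows from (1).
\end{proof}

Let $\Phi_j=\sigma^j\Phi_0\sigma^{-j}$ and $\Phi=\Phi_0\Phi_1\cdots\Phi_{p-1}$. Define
\begin{align*}
M&=\{\,|h|\leq\tfrac14,\ |u|\leq2,\ |u-\zeta^j|\geq\delta\text{ for all }j\,\},\\
U&=\{\,|h|<\tfrac12,\ |u|<3,\ |u-\zeta^j|>\delta/3\text{ for all }j\,\}.
\end{align*}
These subsets of $\cc^2$ are invariant under $\sigma$, $\Phi$ and complex conjugation. On each $N_j$ the map $\Phi$ is rotation through $\vartheta(h)$, and it is the identity where $|h|\geq\frac14$ or $|u|\geq2$. Hence
\begin{equation}\label{eq:commute}
\Phi\sigma=\sigma\Phi\quad\text{on }\cc^2\setminus M .
\end{equation}

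The fixed set of $\sigma$ in $M$ is the disk $A=\pi^{-1}([0,\frac14]\times\{0\})$, and $\Phi$ is the identity near $\partial A$. Let $T_j=\pi^{-1}(\{0\}\times\partial D_j)$. We orient these tori so that $T_j=\sigma^jT_0$.

\begin{lemma}\label{lemma:homology}
For one of the two orientations of $T_0$, and for all $k\in\zz$,
\[ [\Phi^{-k}(A)-A]=k\,\big([T_0]+\cdots+[T_{p-1}]\big)\in H_2(M;\zz). \]
\end{lemma}

\begin{proof}
An element $\Psi$ of the group generated by the $\Phi_j$ covers a map $(h,u)\mapsto(h,\Psi_h(u))$. The path $c_\Psi(h)=\Psi_h(0)$, $0\leq h\leq\frac14$, is a loop in the complement of the disks $D_j$, and is constant near $h=0$. The disk $\Psi(A)$ is the preimage of its graph. After cancelling a neighborhood of the origin, the cycle $\Psi(A)-A$ is therefore the preimage of a closed curve under a circle bundle. Up to one overall sign, its class is $\sum_jm_j(\Psi)[T_j]$, where $m_j(\Psi)$ is the winding number of $c_\Psi$ about $\zeta^j$.

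The map $(h,h')\mapsto\Psi_h(\Psi'_{h'}(0))$ of a square shows that $c_{\Psi\Psi'}$ is homotopic to $c_\Psi$ followed by $c_{\Psi'}$. So each $m_j$ is a homomorphism. By symmetry it is enough to prove that $m_0(\Phi_0^{-1})=\pm1$ and that $m_j(\Phi_0^{-1})=0$ for $j\neq0$.

Consider $q(h,t)=\varphi_{h,t}^{-1}(0)$ on the rectangle $R=[0,\frac14]\times[0,1]$. It equals $c_{\Phi_0^{-1}}$ on the side $t=1$ and vanishes on the other three sides. It never takes a value $\zeta^j$ with $j\neq0$, so these winding numbers are zero. Next, $q(h,t)=1$ if and only if $b(h,t)=0$, and this does not happen on $\partial R$. Thus
\[ \varphi_{h,st}(q(h,t))-\varphi_{h,st}(1),\qquad 0\leq s\leq1, \]
is a homotopy of maps $\partial R\to\cc\setminus\{0\}$ from $q-1$ to $-b$. The function $b$ winds once around $0$ on the side $h=0$ and equals $1$ on the other sides. Hence $m_0(\Phi_0^{-1})=\pm1$.
\end{proof}

Now let a finite group $G$ act symplectically on a closed $4$-manifold $(X,\omega)$, and let $X^\circ$ denote the set of points with trivial stabilizer. We shall always assume that $X\setminus X^\circ$ is the disjoint union of a smooth symplectic surface $Z$ and a finite set. Let $\sigma$ also denote an element of order $p$ in $G$.

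\begin{definition}\label{def:site}
A \emph{twisting site}\/ consists of a $\sigma$-equivariant embedding $U\subset X$ and an embedded $2$-sphere $S\subset X^\circ$ such that
\begin{enumerate}
\item near $M$, the form $\omega$ is a positive constant multiple of $\omega_0$;
\item $gU\cap U=\emptyset$ for $g\notin\langle\sigma\rangle$;
\item $S$ meets $T_0$ transversely in one point and misses $gT_0$ for all $g\neq1$.
\end{enumerate}
\end{definition}

Given a twisting site, put $\Theta=\sum_{g\in G}[gT_0]\in H_2(X;\zz)$. This class is primitive, because $\Theta\cdot[S]=\pm1$. The tori $gT_0$ have trivial normal bundles and are disjoint from each other and from $Z$, so $\Theta^2=\Theta\cdot[Z]=0$.

Choose representatives $g_i$ for the cosets in $G/\langle\sigma\rangle$. Let $J_k:X\to X$ be the bijection that equals $g_i\Phi^kg_i^{-1}$ on $g_iM$ and the identity elsewhere. It need not be continuous. Define
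\[ \rho_k(g)=J_k^{-1}\,g\,J_k\qquad(g\in G). \]
Thus $\rho_0$ is the given action.

\begin{lemma}\label{lemma:action}
Each $\rho_k$ is a smooth action preserving $\omega$. The two-dimensional part of its non-free locus is a smooth surface $Z_k$ with
\[ [Z_k]=[Z]+k\,\Theta . \]
Corresponding components of $Z$ and $Z_k$ have the same self-intersection.
\end{lemma}

\begin{proof}
Outside the compact set $GM$ we have $\rho_k(g)=g$. Let $\widehat J_k$ be the diffeomorphism of the open set $GU$ that equals $g_i\Phi^kg_i^{-1}$ on all of $g_iU$. It agrees with $J_k$ on $GM$, and by (\ref{eq:commute}) it commutes with $G$ on $GU\setminus GM$. Hence $\rho_k(g)=\widehat J_k^{-1}g\widehat J_k$ throughout $GU$. This shows that $\rho_k(g)$ is smooth, and that it is symplectic at the points of $GM$ as well as outside. The surface $Z_k=J_k^{-1}(Z)$ is obtained from $Z$ by replacing each disk $g_iA$ with $g_i\Phi^{-k}(A)$. The remaining statements now follow from Lemma~\ref{lemma:homology}.
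\end{proof}

\section{Topological Conjugacy}\label{section:top}

In this section we assume that $X$ has a twisting site and that $X^\circ$ is simply connected. We need the disk embedding theorem of Freedman and Quinn in the following form (Theorem~5.1A in \cite{fq}; see Theorem~A in \cite{prt} and the comment preceding it). Let $V$ be a connected oriented $4$-manifold with finite fundamental group and equivariant intersection form $\lambda$. Let $D$ be a generically immersed disk in $V$ with boundary embedded in $\partial V$, and suppose that some $a\in\pi_2(V)$ satisfies $\lambda(D,a)=1$ and $\lambda(a,a)=0$. Then $\partial D$ bounds a locally flat embedded disk that induces the same framing on $\partial D$ as $D$ does.

Consider the neighborhood
\[ \nu T=\{\,|h|\leq\tfrac13,\ \delta/2\leq|u-1|\leq2\delta\,\}\subset U \]
of $T_0$. Trivializing $\pi$, we write $\nu T=T^2\times B$, where $T^2=\rr^2/\zz^2$ and $B$ is the rectangle with coordinates $h$ and $|u-1|$. The circle acts by translation along a primitive class $\alpha\in\zz^2=H_1(T^2)$. The $G$-translates of $\nu T$ are disjoint. Let $E$ be the complement of their interiors in $X$.

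Identify $\partial B$ with $\rr/\zz$. For $\gamma\in\zz^2$, define a diffeomorphism of $\partial\nu T=T^2\times\partial B$ by $\tau_\gamma(\xi,s)=(\xi+s\gamma,s)$. Call $\gamma$ \emph{extendable}\/ if $\tau_\gamma$ extends to a $G$-equivariant homeomorphism of $E$. The extendable classes form a subgroup of $\zz^2$.

\begin{lemma}\label{lemma:extend}
The class $2\alpha$ is extendable.
\end{lemma}

\begin{proof}
Let $\widetilde V=E\cap X^\circ$ and $V=\widetilde V/G$. The group $\pi_1(\widetilde V)$ is normally generated by the meridians of the tori $gT_0$, and the spheres $gS$ show that these are trivial. So $\widetilde V$ is the universal cover of $V$, $\pi_1(V)=G$, and $\partial V=T^2\times\partial B$.

Represent a primitive class $\gamma$ by a linear curve in $T^2\times\{0\}$, and frame the curve by this torus. The curve bounds an immersed disk in $V$. Call $\gamma$ \emph{odd}\/ if the disk can be chosen so that its framing differs from the torus framing by an odd integer. We first show that odd classes are extendable.

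By adding local kinks to the disk $D$ we make the difference of framings $\pm1$. Choose $\gamma'$ with $\gamma\cdot\gamma'=1$, and push the torus $\gamma'\times\partial B\subset\partial\nu T$ slightly into $\widetilde V$. It has trivial normal bundle and is disjoint from its translates. It meets one lift of $D$ once and misses the other lifts. With the appropriate orientation, its class $a\in H_2(\widetilde V)=\pi_2(V)$ thus satisfies $\lambda(D,a)=1$ and $\lambda(a,a)=0$. The disk embedding theorem, together with the existence of normal bundles (Section~9.3 in \cite{fq}), gives a topologically embedded submanifold
\[ W=(\partial V\times[0,1])\cup(\text{a $\pm1$-framed $2$-handle along }\gamma)\subset V . \]

We now apply the fishtail argument of Gompf \cite{gompf:cs}. Isotope $\tau_\gamma$ to be the identity near $T^2\times\{0\}$. Extend it as a product over the collar and by the identity over the handle. The other boundary component of $W$ is the torus bundle $T^2\times[0,1]/(\xi,1)\sim(\mu\xi,0)$, where $\mu$ is a right- or left-handed Dehn twist along $\gamma$. A path $v:[0,1]\to\rr^2$ with $\mu v(1)-v(0)\in\zz^2$ defines a fiberwise translation of this bundle, and our map is given by a path with $\mu v(1)-v(0)=\gamma$. One of the constant paths $\pm\gamma'$ satisfies the same equation and defines the identity. Linear interpolation of the two paths is an isotopy, so we can arrange that the extension is the identity on this boundary component. Finally, $\pi_1(W)\to\pi_1(V)$ is trivial, so the preimage of $W$ in $E$ is $G\times W$. Using our homeomorphism on each copy of $W$, and the identity elsewhere, we see that $\gamma$ is extendable.

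It remains to find enough odd classes. If $\widetilde V$ is not spin, it contains an immersed sphere with odd normal Euler number. Tubing a disk into this sphere changes the parity of its framing, so every primitive class is odd. If $\widetilde V$ is spin, then $T^2\times\{0\}$ inherits a spin structure, and $\gamma$ is odd exactly when the induced spin structure on $\gamma$ does not bound. This is the condition $q(\gamma)=1$ for the associated quadratic form $q:H_1(T^2;\zz_2)\to\zz_2$, which satisfies $q(\beta+\gamma)=q(\beta)+q(\gamma)+\beta\cdot\gamma$ (see \cite{johnson}). If $q(\alpha)=1$, we are done. Otherwise choose $\beta$ with $\alpha\cdot\beta=1$. Replacing $\beta$ by $\beta+\alpha$ if necessary, we have $q(\beta)=1$. Then $\beta$ and $\beta+2\alpha$ are both odd, and their difference is extendable.
\end{proof}

\begin{corollary}\label{cor:top}
If $k$ is even, then $\rho_k$ is conjugate to $\rho_0$ by a homeomorphism of $X$.
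\end{corollary}

\begin{proof}
The bijection $J_k$ carries $\rho_k$ to $\rho_0$. It is a diffeomorphism except across the translates of the hypersurface $T^2\times I\subset\nu T$, where $I=\{|h|\leq\frac14,\ |u-1|=\delta\}$ is a segment in the interior of $B$. There it jumps by the rotation through $k\vartheta(h)$. So $(X,\rho_k)$ is equivariantly diffeomorphic to the manifold obtained from $(X,\rho_0)$ by cutting along these hypersurfaces and regluing by this loop of rotations. The regluing replaces $T^2\times B$ with a principal $T^2$-bundle over $B$, trivialized over $\partial B$, whose relative Euler class is $\pm kn\alpha$. In other words, the new $G$-manifold is $E$ with $G\times T^2\times B$ attached by $\tau_{\pm kn\alpha}$. For even $k$ this map extends equivariantly over $E$ by Lemma~\ref{lemma:extend}.
\end{proof}

\section{Surfaces in $\cp^3$ and Seiberg--Witten Invariants}\label{section:sw}

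Let $X$ and $\sigma$ be as in Theorem~\ref{theorem:1}, and let $G=\langle\sigma\rangle$. The $w$-derivative of the equation vanishes on the plane $w=0$, so this plane is transverse to $X$. The non-free locus consists of the smooth hyperplane section $Z=X\cap\{w=0\}$ and possibly the point $(0:0:0:1)$. Pairs consisting of a smooth surface of degree $d$ and a transverse plane form a connected family. Hence $X\setminus Z$ is diffeomorphic to the Milnor fiber $\{x^d+y^d+z^d=1\}$, which is simply connected \cite{milnor}. It follows that $X^\circ$ is simply connected.

\begin{lemma}\label{lemma:site}
The action of $\langle\sigma\rangle$ on $X$ has a twisting site.
\end{lemma}

\begin{proof}
The smooth surfaces of degree $d$ with equation in $\cc[x,y,z,w^p]$ form a connected family, and symplectic parallel transport identifies any two of them equivariantly. So we are free to choose the equation. Smoothness at $(0:0:0:1)$ forces $p$ to divide one of the numbers $d,\,d-1$; call this number $d'$. In the chart $x=1$, put
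\begin{equation}\label{eq:family}
X_\epsilon=\{\,zf+\epsilon Q=0\,\},\qquad f=1-y^pw^p,\qquad Q=1+y^d+z^d+w^{d'},
\end{equation}
and homogenize in degree $d$. The surface $Q=0$ is smooth, so $X_\epsilon$ is smooth for all small $\epsilon>0$.

Identify the space $\cc^2$ of Section~\ref{section:braid} with $\{x=1,\ z=0\}\subset X_0$. Since $f$ does not vanish on the compact set $\overline U$, the family (\ref{eq:family}) is a submersion over the $\epsilon$-line near $\overline U\times\{0\}$. Symplectic parallel transport along $[0,\epsilon]$ gives symplectic embeddings $e_\epsilon:U\to X_\epsilon$ that converge to the inclusion as $\epsilon\to0$. They commute with $\sigma$. They also commute with complex conjugation, since the equation is real.

Let $S$ be the set of points of $X_\epsilon$ at which $x=1$ and $y,z,w$ are real and positive. A point $e_\epsilon(q)$ is real only if $q$ is real. The torus $T_j$ has real points only if $\zeta^j=\pm1$, and for $\zeta^j=-1$ they satisfy $yw<0$. So for small $\epsilon$ the set $S$ misses $e_\epsilon(T_j)$ when $j\neq0$. The real points of $T_0$ with $y,w>0$ are the two points $y=w=\sqrt{1\pm\delta}$. At these points $Q>0$, while $f$ takes opposite signs. Since $zf=-\epsilon Q$ on $X_\epsilon$, exactly one of their images lies in $S$. There complex conjugation acts as $-1$ on the tangent plane of $e_\epsilon(T_0)$, so this torus is transverse to the real locus.

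Finally we check that $S$ is a sphere. This is the simplest case of Viro's patchworking \cite{viro}, and it can be seen directly. The set $S$ is given by
\[ \frac{z+\epsilon Q}{y^pzw^p}=1 . \]
In the coordinates $(\log y,\log z,\log w)$ the left side is a positive combination of exponentials of linear functions. Since $d\geq2p+2$, we have $\frac{p+1}{d}+\frac{p}{d'}<1$, i.e.\ the exponent $(p,1,p)$ lies in the interior of the Newton polytope of $Q$. Hence the left side is a proper, strictly convex function. Its level set $S$ is nonempty, and it is regular because $X_\epsilon$ is smooth. So $S$ is the smooth boundary of a compact convex body. It lies in $X_\epsilon^\circ$, as $x$ and $w$ do not vanish on it.
\end{proof}

We now have symplectic actions $\rho_k$ on $X$. Their fixed surfaces $Z_k$ are connected and satisfy $[Z_k]=H+k\Theta$, where $H$ is the hyperplane class.

Recall that the Seiberg--Witten basic classes of a closed oriented $4$-manifold with $b_2^+>1$ form a finite set, which is preserved by orientation-preserving diffeomorphisms. We regard them as elements of $H_2$. The canonical class $K$ of a symplectic form is a basic class \cite{taubes}. On a minimal surface of general type with $b_2^+>1$, the only basic classes are $\pm K$ (see \cite{witten} and \cite{morgan}). For our surface these are $\pm(d-4)H$.

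\begin{corollary}\label{cor:distinct}
If the images of $\rho_k$ and $\rho_l$ are conjugate in $\mathrm{Diff}(X)$, then $|k|=|l|$.
\end{corollary}

\begin{proof}
A conjugating diffeomorphism $\phi$ takes $Z_k$ to $Z_l$, so $\phi_*[Z_k]=\pm[Z_l]$. Both classes have square $d>0$, so $\phi$ preserves orientation, and therefore $\phi_*H=\pm H$. The two signs agree because $[Z_k]\cdot H=[Z_l]\cdot H=d$. Subtracting, we get $k\,\phi_*\Theta=\pm\, l\,\Theta$. Since $\Theta$ is primitive, $|k|=|l|$.
\end{proof}

By Corollaries~\ref{cor:top} and~\ref{cor:distinct}, the actions $\rho_0,\rho_2,\rho_4,\dots$ have all the properties claimed in Theorem~\ref{theorem:1}, whose proof is now complete. The same homology classes show that the new actions cannot be made holomorphic.

\begin{corollary}\label{cor:complex}
For $k\neq0$, the action $\rho_k$ preserves no complex structure on $X$.
\end{corollary}

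\begin{proof}
The Euler characteristic of $X$ is $d^3-4d^2+6d$ and its signature is $(4d-d^3)/3$. A complex structure inducing the opposite orientation would have $c_1^2>3c_2>9$, contrary to the Bogomolov--Miyaoka--Yau inequality. One inducing the given orientation has $c_1^2>0$ and so is projective. Its canonical class is a basic class, so $H$ has type $(1,1)$. If $\rho_k$ were holomorphic, then $[Z_k]$ and hence $k\Theta$ would also have type $(1,1)$. Since $\Theta\neq0$ and $\Theta^2=\Theta\cdot H=0$, this contradicts the Hodge index theorem.
\end{proof}

\section{Generalization to Other Groups}\label{section:generalization}

Let $G$ be any nontrivial finite group, and let $\sigma\in G$ have prime order $p$. We shall attach copies of a surface with a $\langle\sigma\rangle$-action to a free $G$-manifold by symplectic sums along tori. The point that needs care is to keep the class of the fixed surface in the span of the basic classes. For this we use a torus on which a certain holomorphic $2$-form has nearly constant phase. Put
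\[ c=2p-2,\qquad d=2pc,\qquad r=d-c-3 . \]
Then $d>2p+c$, and $r+1=d-2p$ is a multiple of $p$ larger than $p$.

\begin{lemma}\label{lemma:Y}
There is a compact K\"ahler surface $(Y,\omega)$ with a holomorphic $\langle\sigma\rangle$-action preserving $\omega$ such that
\begin{enumerate}
\item the fixed set consists of a connected curve $C$ with $C^2>0$ and finitely many points, and $Y^\circ$ is simply connected;
\item there is a twisting site $(U,S)$;
\item there is an invariant Lagrangian torus $L\subset Y^\circ$, disjoint from $\overline U\cup S$, on which $\sigma$ acts by a translation;
\item there is a holomorphic $2$-form $\Omega$ with divisor $rC$ whose real part restricts to an area form on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the weighted projective space in which $x,y,w$ have weight $1$ and $z$ has weight $c$, and let $\sigma$ multiply $w$ by $\zeta$. This space is the cone over the $c$-th Veronese embedding of the plane $z=0$, and it is smooth away from its vertex. Choose the Veronese embedding to be $U(3)$-equivariant. The cone then inherits a K\"ahler form that is preserved by $\sigma$, is reversed by complex conjugation, and restricts to $c\,\omega_0$ on the plane.

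Let $Y$ be the surface of weighted degree $d$ given in the chart $x=1$ by $zf+\epsilon Q=0$, where now
\[ f=1-y^pw^p+\kappa\,yw^{r+1},\qquad Q=1+y^d+z^{d/c}+w^d . \]
First choose $\kappa>0$ so small that $|\kappa yw^{r+1}|<\frac12|1-y^pw^p|$ on $\overline U$. Next choose $R$ so large that the Lagrangian torus $L_0=\{|y|=1,\ |w|=R\}\subset\cc^2$ misses $\overline U$ and $|1-y^pw^p|<\frac12|\kappa yw^{r+1}|$ on $L_0$. Finally let $\epsilon>0$ be small.

The surface $Q=0$ is smooth and misses the vertex. So the same holds for $Y$, and the two surfaces are equivariantly diffeomorphic. The fixed set in $Y$ consists of the smooth ample curve $C=\{w=0\}$ and finitely many points with $x=y=0$. The complement of $C$ is diffeomorphic to the Milnor fiber of $x^d+y^d+z^{d/c}$. This proves (1).

The proof of Lemma~\ref{lemma:site} now gives (2). Indeed, $f$ does not vanish on $\overline U$ and has the same sign as $1-y^pw^p$ at the real points of $T_0$. The exponent $(p,1,p)$ is interior to the Newton polytope of $Q$ because $d>2p+c$. The new monomial of $f$ adds one more positive term to the convex function defining $S$.

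Since $f\neq0$ on $L_0$, the parallel transport $e_\epsilon$ is also defined near $L_0$. Put $L=e_\epsilon(L_0)$. The only real point of $L_0$ with $y,w>0$ is $(1,R)$. There $f>0$, so its image has $z<0$. Thus $L\cap S=\emptyset$, which proves (3).

By adjunction the canonical bundle of $Y$ is $\mathcal O(r)$. Its section $w^r$ has divisor $rC$, and in the chart $x=1$ it is the form
\[ \Omega=\frac{w^r\,dy\wedge dw}{\partial_z(zf+\epsilon Q)} . \]
Let $\theta_1=\arg y$ and $\theta_2=\arg w$. As $\epsilon\to0$, the pullback of $\Omega$ to $L_0$ converges uniformly to
\[ \frac{w^r\,dy\wedge dw}{f}=-\frac1\kappa\left(1+\frac{1-y^pw^p}{\kappa yw^{r+1}}\right)^{-1}d\theta_1\wedge d\theta_2 . \]
By the choice of $R$, the real part of this form is nowhere zero. This proves (4).
\end{proof}

The free piece comes from Gompf's method of prescribing fundamental groups \cite{gompf:sum}. The tori that we use for it are products of a circle with closed braids, as in \cite{fs} and \cite{ep}.

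\begin{lemma}\label{lemma:N}
There is a closed symplectic $4$-manifold $N$ containing a symplectic torus $F$ of self-intersection $0$, such that $\pi_1(N\setminus F)=\pi_1(N)=G$ and the image of $\pi_1(F)$ is conjugate to $\langle\sigma\rangle$.
\end{lemma}

\begin{proof}
Choose a closed oriented surface $\Sigma$ and an epimorphism $\pi_1(\Sigma,*)\to G$. For a smooth loop $\ell:\rr/\zz\to\Sigma$, the torus $F_\ell=\{(s,t,\ell(t))\}\subset T^2\times\Sigma$ is symplectic for a product form and has trivial normal bundle. Let $\ell_0$ be a loop that avoids $*$, stays at a point $q$ for $0\leq t\leq\frac12$, and represents the conjugacy class of $\sigma$. Put $F=F_{\ell_0}$. Let $\ell_1,\dots,\ell_m$ be loops in $\Sigma\setminus\{q\}$ that stay at $*$ for $\frac12\leq t\leq1$ and generate the kernel of $\pi_1(\Sigma\setminus\{q\},*)\to G$, with $\ell_1$ constant. The tori $F_{\ell_1},\dots,F_{\ell_m}$ miss $F$, and a small perturbation of the loops makes them disjoint from each other.

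Let $N$ be obtained by taking the symplectic sum along each of these $m$ tori with a fiber of a rational elliptic surface $E(1)$. The complement of a fiber in $E(1)$ is simply connected, so each sum kills the image of the fundamental group of the corresponding torus. The group $\pi_1(T^2\times\Sigma\setminus F)$ is generated by $\pi_1(\Sigma\setminus\{q\})$ and $\pi_1(T^2\times\{*\})$. The first sum kills the latter subgroup, and the other sums then kill the loops $\ell_i$. So $\pi_1(N\setminus F)$ is a quotient of $G$. It also surjects onto $\pi_1(N)=\pi_1(\Sigma)/\langle\!\langle\ell_1,\dots,\ell_m\rangle\!\rangle=G$, so it equals $G$. The image of $\pi_1(F)$ is generated by the class of $\ell_0$.
\end{proof}

Next we make $L$ symplectic without changing $\omega$ near $M$. On an invariant Weinstein neighborhood of $L$ choose coordinates in which $L=\{\xi_1=\xi_2=0\}$, $\omega=d\theta_1\wedge d\xi_1+d\theta_2\wedge d\xi_2$, and $\sigma$ translates $(\theta_1,\theta_2)$. The inclusion of $U$ in $\cc^2\setminus\{u^p=1\}$ is a homotopy equivalence, so by Alexander duality $H_2(U)$ is generated by the tori $T_j$. Subtract from $[\mathrm{Re}\,\Omega]$ a suitable combination of the Poincar\'e duals of the spheres $\sigma^jS$. Since these spheres are dual to the $T_j$ and miss $L$, we get a class that vanishes on $H_2(U)$ but not on $[L]$. After rescaling and averaging, we obtain an invariant closed $2$-form $\eta$ that vanishes near $M$ and equals $d\theta_1\wedge d\theta_2$ near $L$.

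For small $s>0$ the two invariant forms
\[ \omega^\pm=\pm\,\omega+s\eta \]
are symplectic and induce the same orientation of $Y$ and the same area form on $L$. We will use $\omega^+$ to construct our manifold, and $\omega^-$ only to produce a second basic class. Changes of sign of this kind were used by Smith \cite{smith}, following McMullen and Taubes \cite{mt}, to construct inequivalent symplectic forms.

Let $\widetilde N$ be the universal cover of $N$, and let $\widetilde F$ be a component of the preimage of $F$ with stabilizer $\langle\sigma\rangle$. The group $SL_2(\zz)$ acts transitively on the epimorphisms $\zz^2\to\zz_p$. So after rescaling the form on $N$ there is an equivariant area-preserving identification of $\widetilde F$ with $L$. Frame $L$ by $\partial/\partial\xi_2$, and frame $\widetilde F$ by lifting a framing of $F$. With these choices we form the $G$-equivariant symplectic sum \cite{gompf:sum}
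\[ X_G=\big[\widetilde N\setminus G\widetilde F\,\big]\ \cup\ \big[\,G\times_{\langle\sigma\rangle}(Y\setminus L)\,\big], \]
using $\omega^+$ on each copy of $Y$ and a tubular neighborhood of $L$ in $Y^\circ$ that misses $\overline U$ and the spheres $\sigma^jS$.

The non-free locus of $X_G$ consists of the surface $Z=G\times_{\langle\sigma\rangle}C$ and finitely many points, and $(U,S)$ is a twisting site for the action of $G$. By Lemma~\ref{lemma:N}, $\widetilde N\setminus G\widetilde F$ is simply connected. By Lemma~\ref{lemma:Y}, $\pi_1(Y^\circ\setminus L)$ is normally generated by the meridian of $L$. Each copy of $Y$ is attached along a single neck, so van Kampen's theorem shows that $X_G^\circ$, and hence $X_G$, is simply connected. Moreover $b_2^+(X_G)>1$, since $C^2>0$ and the span of $[T_0]$ and $[S]$ is indefinite and orthogonal to $[C]$.

\begin{lemma}\label{lemma:basic}
There are basic classes $K^+$ and $K^-$ of $X_G$ with $K^+-K^-=2r[Z]$.
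\end{lemma}

\begin{proof}
Form the sum a second time with $\omega^-$ in place of $\omega^+$, making the same choices on $\widetilde N$. The two symplectic tubular neighborhoods $L\times D^2\to Y$ induce the same framing, so they differ by an isotopy supported near $L$. Hence the two sums are identified by an orientation-preserving diffeomorphism that is the identity on the part coming from $\widetilde N$ and near $Z$. Their canonical classes $K^\pm$ are thus both basic classes of $X_G$, by \cite{taubes}.

An oriented Lagrangian plane field along $L$ trivializes the canonical bundle near $L$, and so defines a relative canonical class in $H^2(Y,L)\cong H_2(Y\setminus L)$. For the form $\omega$ and the plane field $TL$ this class is $r[C]$. Indeed, $\Omega$ has divisor $rC$, and by Lemma~\ref{lemma:Y}(4) its phase on $TL$ is a null-homotopic map $L\to S^1$. The $\omega$-Lagrangian planes spanned by
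\[ \frac{\partial}{\partial\theta_1}\quad\text{and}\quad\cos t\,\frac{\partial}{\partial\theta_2}+\sin t\,\frac{\partial}{\partial\xi_2},\qquad 0\leq t\leq\frac\pi2, \]
give a homotopy from $TL$ to the plane field $\Pi$ spanned by $\partial/\partial\theta_1$ and $\partial/\partial\xi_2$. This plane field is Lagrangian for all the forms $\pm\omega+s'\eta$ with $0\leq s'\leq s$. Therefore the canonical class of $\omega^\pm$ relative to $\Pi$ is $\pm r[C]$.

In either of the two product neighborhoods $L\times D^2$, the plane field $\Pi$ along $L$ is spanned by $\partial/\partial\theta_1$ and the same constant vector in $D^2$, by our choice of framing. Seen from $\widetilde N$, the resulting trivialization of the canonical bundle over the necks is thus the same for both signs. Let $K_N$ be the canonical class of $\widetilde N\setminus G\widetilde F$ relative to this trivialization. Adding the relative classes of the pieces gives $K^\pm=K_N\pm r[Z]$.
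\end{proof}

We can now extend Theorem~\ref{theorem:1} to all finite groups.

\begin{theorem}\label{theorem:2}
For every nontrivial finite group $G$ there is a closed simply connected symplectic $4$-manifold $(X_G,\omega_G)$ with infinitely many effective $G$-actions that preserve $\omega_G$ and are conjugate to each other by homeomorphisms, such that no two of them have conjugate images in $\mathrm{Diff}(X_G)$.
\end{theorem}

\begin{proof}
Let $\omega_G$ be the form on $X_G$ constructed from $\omega^+$. Consider the actions $\rho_k$ of Lemma~\ref{lemma:action} for even $k>0$. They preserve $\omega_G$, and they are topologically conjugate by Corollary~\ref{cor:top}.

Let $m_k$ be the largest divisibility of a nonzero class of the form
\[ 2r[Z_k]-(K-K')\in H_2(X_G;\zz), \]
where $K$ and $K'$ are basic classes and the components of $Z_k$ are oriented in any way. There are only finitely many such classes, so $m_k$ is finite. A diffeomorphism that conjugates the image of $\rho_k$ to that of $\rho_l$ takes $Z_k$ to $Z_l$. It preserves orientation, since all components of these surfaces have positive self-intersection. Hence it permutes the basic classes, and $m_k=m_l$. On the other hand, Lemmas~\ref{lemma:action} and~\ref{lemma:basic} give
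\[ 2r[Z_k]-(K^+-K^-)=2rk\,\Theta, \]
so $m_k\geq2rk$. Any subsequence along which $m_k$ is strictly increasing is the required family.
\end{proof}

\begin{remark}
The fixed surfaces of our actions are not homologous, so the conjugating homeomorphisms act nontrivially on homology. Our argument does not distinguish actions with homologous fixed surfaces. Nor does it apply to free actions, for which the existence of exotic families on manifolds with nontrivial Seiberg--Witten invariants was raised as a problem in \cite{fss}.
\end{remark}

\begin{remark}
We do not know whether the quartic or the quintic surface has exotic symplectic involutions. For the reflection of the quartic our method cannot work. The invariant part of the homology has $b_2^+=1$ in that case, so it contains no nonzero class $\Theta$ with $\Theta^2=\Theta\cdot H=0$.
\end{remark}

\end{document}
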